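\documentclass[10pt,reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

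\title{The white noise KdV flow on the line is Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Korteweg--de Vries flow on the real line, with white noise initial data, is a Bernoulli flow of infinite entropy. The same is true in every uniformly moving frame. This determines the flow up to measure-theoretic isomorphism: it is conjugate to the linear Airy flow and to the flow of spatial translations.
\end{abstract}

\maketitle

\section{Introduction}

The Korteweg--de Vries equation
\begin{equation}\label{KdV}
\partial_t q=-q'''+6qq'
\end{equation}
conserves $\int q^2$. Formally, it therefore preserves white noise, the centered Gaussian measure whose covariance is the $L^2$ inner product. On the circle this was proved by Quastel and Valk\'o \cite{QV} and by Oh \cite{Oh}. There the conservation laws prevent the flow from being ergodic.

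On the line, Killip, Murphy, and Visan \cite{KMV} constructed solutions for almost every sample of white noise and showed that they form a measure-preserving group. They conjectured that this group is mixing. The conjecture was recently proved by Zhang and Liu \cite{ZL}, using a Hopf argument based on double commutation.

Mixing leaves the isomorphism type of a flow wide open. The strongest property in the ergodic hierarchy is that of being \emph{Bernoulli}, which means that the time-one map is isomorphic to the shift on a sequence of independent, identically distributed random variables. By Ornstein's theory \cite{Orn}, Bernoulli flows are classified by their entropy. We prove the following.

\begin{theorem*}
The KdV flow on the line, endowed with white noise measure, is a Bernoulli flow of infinite entropy. The same holds in every frame moving at constant velocity.
\end{theorem*}

The precise statement is Theorem~\ref{T:main}. It follows that the flow has the Kolmogorov property and countable Lebesgue spectrum, and that it is mixing of all orders. Moreover, there is a measure-preserving change of variables that turns \eqref{KdV} into the Airy equation $\partial_tq=-q'''$.

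The closest results of this kind concern particles. The infinite gas of hard rods is a Kolmogorov system \cite{Sinai}, and it is Bernoulli when effective velocities near zero are excluded \cite{AGL}. White noise may also be pictured as a gas. The Lax operator has localized eigenfunctions \cite{DL}, and these should travel like particles that shift one another when they meet. For the Toda lattice, such a picture was established by Aggarwal \cite{Agg}.

This picture shows what must be overcome. Infinitely many high-energy particles overlap each point, so the gas never regenerates. Each particle that passes the origin displaces all those that come later. Finally, some particles have arbitrarily small velocity and wander diffusively about the origin. They resemble the scenery in Kalikow's example \cite{Kal} of a Kolmogorov system that is not Bernoulli.

We show that observations made during $[-T,0]$ and $[0,T]$ can be coupled to independent copies with a time-averaged error $O(T^{-c})$. Since these errors are summable over dyadic $T$, the Bernoulli property then follows from a criterion of Shields \cite{Sh}.

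Section~\ref{S:prelim} encodes white noise by the atoms of its two half-line spectral measures, which form a Poisson process. This auxiliary fact is the continuum analogue of the Dirichlet structure of the $\beta$-ensemble Jacobi matrices \cite{DE,NTT}; we include a proof. In Section~\ref{S:transfer}, we construct the transfer matrix between two space-time points and locate the set of energies where it is not exponentially large.

Section~\ref{S:stability} contains the main analytic step: the distant future depends on the outgoing atoms only through a small amount of information. To see this, we compare two transfer matrices, in the spirit of Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}, and solve a $\bar\partial$ problem supported on the set just mentioned. The idea comes from nonlinear steepest descent \cite{DZ,MM}.

Section~\ref{S:indep} removes the remaining dependence. The effect of a slow particle is imitated by a few faster ones, which can be hidden in the Poisson fluctuations. The small amount of information left over is then eliminated by using two different space-time origins. We complete the proof and compute the entropy in Section~\ref{S:Bernoulli}.

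\section{Notation and preliminaries}\label{S:prelim}

Primes denote derivatives in $x$ and dots denote derivatives in the spectral parameter $z$. We take $\Im z\ge0$ and extend functions to the lower half-plane by $F(\bar z)=\overline{F(z)}$. We write $\kappa=\langle z\rangle^{1/2}$, $D(z,r)$ for a disc, and $\|\cdot\|_p$ for the norm in $L^p(d\PP)$. The constants $c,C>0$ may change from line to line. A statement depending on a large parameter $T$ holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O_n(T^{-n})$ for every $n$.

\subsection{Weyl solutions}
Let $q=B'$ be white noise, with $B(0)=0$. The solutions of $-\psi''+q\psi=z\psi$ are $C^1$; we write $\Psi=(\psi,\psi')^T$. Almost surely, both ends of the line are limit point \cite{DL}. For $\Im z>0$, let $\psi_\pm$ be the solution that is square integrable at $\pm\infty$, with $\psi_\pm(0)=1$. Set
\begin{gather*}
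m_\pm=\frac{\psi_\pm'}{\psi_\pm},\qquad g=\frac1{m_--m_+},\qquad A_\pm(x)=\Bigl|\int_x^{\pm\infty}|\psi_\pm|^2\Bigr|,\\
U_\pm=\frac{|\psi_\pm|^2}{A_\pm}=\frac{\Im z}{|\Im m_\pm|},\qquad \Xi_\pm=U_\pm\,(1,m_\pm)^T(1,\overline{m_\pm}).
\end{gather*}
Thus $g$ is the diagonal Green's function, $\pm m_\pm$ are Herglotz functions of $z$, and
\begin{equation}\label{Ric}
q=m_\pm'+m_\pm^2+z,\qquad m_\pm=\frac{g'\mp1}{2g}.
\end{equation}
The functions $m_\pm(0;\cdot)$ determine $q$; see \cite{EGNT} for this theorem in the case of distributional potentials.

\begin{lemma}\label{L:local}
Let $K(x)=1+\sup_{|y-x|\le2}|B(y)-B(x)|$ and $\kappa_x=\kappa+K(x)$. Transfer matrices within $[x-1,x+1]$ have norm at most $e^{C\kappa_x}$. At the point $x$,
\[
U_\pm(\kappa_x^2+|m_\pm|^2)\lesssim\kappa_x^3,\qquad |m_\pm|\lesssim\frac{\kappa_x^3}{\Im z},\qquad |g|\lesssim\frac{\kappa_x}{\Im z}.
\]
\end{lemma}

\begin{proof}
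With $B_0=B-B(x)$ and $\phi=\psi'-B_0\psi$, the equation reads $\psi'=B_0\psi+\phi$, $\phi'=-(B_0^2+z)\psi-B_0\phi$. In the variables $(\kappa_x\psi,\phi)$, its coefficients are $O(\kappa_x)$. This gives the first claim. It also shows that for $|y-x|\le c/\kappa_x$,
\[
\psi(y)=\psi(x)+(y-x)\psi'(x)+O\bigl(c|\psi(x)|+c^2\kappa_x^{-1}|\psi'(x)|\bigr).
\]
For small $c$, integration on either side of $x$ yields the first inequality. The others follow from $U_\pm|\Im m_\pm|=\Im z$ and $|g|\le|\Im m_+|^{-1}$.
\end{proof}

\subsection{The flow}
We use the following results of \cite{KMV}; see Proposition~6.7, Theorem~7.1 and its proof, and Corollaries~7.4 and~7.5 there. Commutation with translations is inherited from the approximating flows, which are unique by \cite[Proposition~6.8]{KMV}.

\begin{theorem}[\cite{KMV}]\label{T:KMV}
The solutions $q(t)$ define a strongly continuous group of transformations that preserve white noise and commute with translations. For $z$ in a nonempty open set $\mathcal A\subset\C\setminus\R$, symmetric under conjugation, the Green's function of $q(t)$ has a version such that $g,1/g\in C_tH^\sigma_{\rm loc}$ for all $\sigma<\frac32$, \eqref{Ric} holds, and
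\begin{equation}\label{green}
\partial_t\tfrac1{2g}=\bigl(\tfrac{2q+4z}{2g}\bigr)'.
\end{equation}
\end{theorem}

\subsection{Poisson coordinates}
As in Halperin's calculation \cite{Hal}, let
\[
\mathsf A(z)=\Ai(4^{1/3}e^{-i\pi/3}z),\qquad \Omega=\dot{\mathsf A}/(2\mathsf A)\qquad(\Im z\ge0).
\]
Then $\Omega$ is analytic up to the real axis, and
\begin{equation}\label{Omega}
\dot\Omega=-2(\Omega^2+z),\qquad \Omega(z)=i\sqrt z-\tfrac1{8z}+O(|z|^{-5/2}).
\end{equation}
On $\R$ write $\Omega=-\gamma+i\pi N$. By \eqref{Omega}, $\dot N=4\gamma N$ and $N>0$. So $\Omega$ is a Herglotz function with measure $N\,d\lambda$. By \cite[(9.11.4)]{DLMF}, $|\mathsf A(\lambda)|^2$ is a multiple of $\int_0^\infty s^{-1/2}e^{-2\lambda s-s^3/6}\,ds$. Hence $\gamma$ is positive and decreasing.

An \emph{atom} is a triple $p=(\pm,\lambda,y)$ with $\lambda,y\in\R$. It represents a mass $e^{-y}$ at $\lambda$ in the Herglotz measure $\rho_\pm$ of $\pm m_\pm(0;\cdot)$.

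\begin{lemma}\label{L:Poisson}
The measures $\rho_\pm$ are pure point. Their atoms form a Poisson process $\omega$ with intensity $d\nu=2N(\lambda)\exp(-2e^{-y})\,d\lambda\,dy$ for each sign, and
\begin{equation}\label{mrep}
\pm m_\pm(0;z)=\Omega(z)+\int\frac{d\rho_\pm(\lambda)-N(\lambda)\,d\lambda}{\lambda-z}.
\end{equation}
\end{lemma}

\begin{proof}
The two half-lines are independent and related by reflection, so we treat $\mathfrak m=-m_-$. It solves $d\mathfrak m=(z+\mathfrak m^2)\,dx-dB$. At finitely many energies in the upper half-plane, this diffusion has only one stationary law with $\Im\mathfrak m>0$. Indeed, any solution lies in the Weyl discs of the driving noise, and these shrink to points.

Now let $\mathfrak m$ denote the right side of \eqref{mrep}, built from a Poisson process. By Echeverr\'ia's theorem \cite[Theorem~4.9.17]{EK}, its law is stationary if the generator applied to each test function has mean zero. By Fourier inversion, it suffices to test $F=\exp(-\sum c_j\mathfrak m(z_j))$, where the $z_j$ come in conjugate pairs and $\varphi(\lambda)=\sum c_j/(\lambda-z_j)$ is imaginary on $\R$. Put $u=2N/(2+\varphi)$ and $S=\sum c_j$. Under the complex weight $F/\E F$, the first two cumulants of $\mathfrak m(z)$ are
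\[
G(z)=\Omega(z)+\int\frac{u-N}{\lambda-z}\,d\lambda,\qquad G_2(z)=\int\frac{2N\,d\lambda}{(2+\varphi)^2(\lambda-z)^2}.
\]
So we must show that
\begin{equation}\label{loop}
\sum c_j\bigl(z_j+G(z_j)^2+G_2(z_j)\bigr)=\tfrac12S^2.
\end{equation}

Consider $\mathcal F=\varphi\,(G^2+z)+2(G-\Omega)^2$. The jumps of $G$ and $\Omega$ across $\R$ are $2\pi iu$ and $2\pi iN$. As $\varphi u=2(N-u)$, the jump of $\mathcal F$ is
\[
8\pi i\gamma(u-N)=2\pi i\dot N\bigl(\tfrac2{2+\varphi}-1\bigr).
\]
Partial fractions give $G-\Omega=-\Omega\varphi/(2+\varphi)+O(1/|z|)$ at infinity, so $z\mathcal F\to S^2/2$. By the residue theorem and integration by parts,
\[
\sum c_j\bigl(z_j+G(z_j)^2\bigr)=\tfrac12S^2+\int\frac{2N\dot\varphi}{(2+\varphi)^2}\,d\lambda,
\]
which is \eqref{loop}.
\end{proof}

From now on we identify $q$ with $\omega$. Recall Mecke's formula,
\[
\E\sum_{p\in\omega}F(p,\omega)=\int\E F(p,\omega+p)\,d\nu(p).
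\]
It shows that almost sure properties of $\omega$ hold for $\omega+p$ as well, for $\nu$-almost every $p$. We ignore the exceptional $p$.

\begin{lemma}\label{L:real}
For each real $\lambda$, the functions $m_\pm$ almost surely have real vertical limits at $\lambda$, with vertical derivatives $\pm1/U_\pm(\lambda)$. On compact subsets of the closed upper half-plane,
\begin{gather}
\E|m_\pm|^{1/4}+\E\, U_\pm^{-1/4}\lesssim1,\qquad \sup_\zeta\PP(|m_\pm-\zeta|<r)\lesssim r^{1/2},\label{frac}\\
\E\min\{1,|m_\pm(z)-m_\pm(z')|\}+\E|\Xi_\pm(z)-\Xi_\pm(z')|^p\lesssim_p|z-z'|^{c_0}.\label{Holder}
\end{gather}
Here $1\le p<\infty$, and $c_0>0$ does not depend on $p$.
\end{lemma}

\begin{proof}
We use \eqref{mrep} and $1/U_\pm=\int|\lambda-z|^{-2}d\rho_\pm$. Atoms far from $z$ contribute smooth functions with finite variance. For the others, use the subadditivity of $s\mapsto s^{1/4}$ and the local integrability of $|\lambda-z|^{-3/4}$. This gives the limits and the moment bounds. It also shows that the increments of $m_\pm$ and $1/U_\pm$ have $\frac14$-moments $O(|z-z'|^{1/4})$. Since $\Xi_\pm$ has all moments by Lemma~\ref{L:local}, \eqref{Holder} follows from the inequalities of Chebyshev and Cauchy--Schwarz.

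Except with probability $e^{-cR}$, there is an atom with $\lambda\in[R,2R]$ and mass in $[1,2]$. Given all other data, this mass has a bounded density. So the probability in \eqref{frac} is $O(Rr+e^{-cR})$. Take $R=r^{-1/2}$.
\end{proof}

As $m_+$ and $m_-$ are independent, $g$ also has a bounded fractional moment.

\subsection{Locality}
For $\vartheta>0$ let $\mathcal S_\vartheta=\{z:\Im z\ge0,\ \vartheta|\Re z|\le1+\Im z\}$.

\begin{lemma}\label{L:loc}
Let $q,\wt q$ be white noises, coupled in any way, and let $E_L$ be the event that $\sup_{|x|\le L}|B-\wt B|\le e^{-L}$. For $z\in\mathcal S_\vartheta$ and $x=0$,
\[
\E\bigl[1_{E_L}\min\{1,|m_\pm-\wt m_\pm|+|\Xi_\pm-\wt\Xi_\pm|\}\bigr]\lesssim\kappa^Ce^{-cL}.
\]
\end{lemma}

\begin{proof}
We claim that for some $s>0$ and all nonreal $z\in\mathcal S_\vartheta$,
\begin{equation}\label{decay}
\E\sup_{[j,j+1]}|\Psi_+|^s\lesssim\kappa^Ce^{-cj},\qquad j\ge0.
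\end{equation}
If $\Im z\ge1$, then $U_+\gtrsim K^{-3}$ by Lemma~\ref{L:local}. The process $K$ has finite range of dependence, and $A_+(j)=A_+(0)\exp(-\int_0^jU_+)$. Thus \eqref{decay} follows from that lemma.

If $\Im z\le1$, we argue as in \cite{CKM}. Let $\mathbf T$ be the transfer matrix from $n$ to $0$ and let $v$ be a fixed unit vector. Then $|\mathbf Tv||\Psi_-(0)|\ge|\det(v,\Psi_-(n))|$. By \eqref{frac} and stationarity,
\[
\E\log|\mathbf Tv|\ge-n\Re\Omega(z)-C.
\]
Here $-\Re\Omega$ is bounded below, since it is continuous, equals $\frac12\E U_-$ off the real axis, and equals $\gamma$ on it. Fixing $n$ large and then $s$ small, we obtain $\E|\mathbf Tv|^{-s}\le e^{-c}$. The direction of $\Psi_+(x)$ depends only on $q|_{(x,\infty)}$, so this bound can be iterated. Together with \eqref{frac}, it gives \eqref{decay} with a smaller $s$.

Integrating the derivative of the Wronskian gives
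\[
\wt m_+(0)-m_+(0)=\int_0^\infty(\wt B-B)(\psi_+\wt\psi_+)'\,dx.
\]
By \eqref{decay}, this proves the bound for $m_+$. The bound for $\Xi_+$ follows when $\Im z\ge e^{-c'L}$, with $c'$ small, because $|U_+-\wt U_+|\le U_+\wt U_+|m_+-\wt m_+|/\Im z$. The remaining case reduces to this one by \eqref{Holder}. The other sign is symmetric.
\end{proof}

\section{The transfer matrix along the flow}\label{S:transfer}

Fix a velocity $V\in\R$. From now on, we write $q(t,x)$ for the solution evaluated at $(t,x+Vt)$, and we set $\cD=\partial_t-V\partial_x+\partial_x^3$.

\begin{prop}\label{P:M}
Almost surely there is an evolution $\psi(t,x;z)$ of the solutions of $-\psi''+q(t)\psi=z\psi$ with the following properties. For fixed $t$, the matrix $M(z;t,x)$ taking $\Psi(0,0)$ to $\Psi(t,x)$ is almost surely entire, real on $\R$, and unimodular. It takes Weyl solutions to Weyl solutions. For $\Im z>0$, the evolved Weyl solutions obey
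\begin{align}
\cD\log\psi_\pm&=2m_\pm^3+6zm_\pm,\label{mKdV}\\
\cD\log A_-&=6U_-(|m_-|^2+\Re z)-U_-^3-\tfrac32(U_-^2)'.\label{current}
\end{align}
\end{prop}

\begin{proof}
Suppose $u_i\in C_tW^{1,4}_{\rm loc}$ and $\cD u_i\in L^1_{\rm loc}+\partial_xL^2_{\rm loc}$. Mollification in $x$ proves the chain rule
\begin{equation}\label{chain}
\cD F(u)=F_i\,\cD u_i+\tfrac32(F_{ij}u_i'u_j')'-\tfrac12F_{ijk}u_i'u_j'u_k'.
\end{equation}

First let $z$ lie in a countable dense subset of $\mathcal A$, symmetric under conjugation. Put $r=1/(2g)$ and $a=g'/(2g)$. By \eqref{Ric} and \eqref{green}, there is $h$ with $h'=r$ and $\cD h=r(6a^2+2r^2+6z)$. By \eqref{chain}, $\cD\log r^{-1/2}=2a^3+6ar^2+6za$. Since $m_\pm=a\mp r$, the functions $\psi_\pm=r^{-1/2}e^{\mp h}$ satisfy \eqref{mKdV}. Their Wronskian is constant.

Let $\psi,\phi$ be two such functions, at energies $z,\zeta$, with logarithmic derivatives $m,n$. Then $(m-n)'=\zeta-z-(m^2-n^2)$. Using this in \eqref{chain}, first for $\psi\phi$ and then for its product with $n-m$, we find
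\begin{equation}\label{bilinear}
\cD(\psi\phi)=J',\quad \cD(\psi\phi'-\psi'\phi)=(z-\zeta)J,\quad J=6\psi'\phi'+3(z+\zeta)\psi\phi.
\end{equation}
(For eigenfunctions, the first identity also appears in \cite{ZL}.)

Fix $\zeta$ and its two functions $\phi_\pm$. For any $z\in\C$, the Wronskians $\mathbf w$ of a solution $\psi$ with $\phi_\pm$ determine $\psi$. They satisfy a linear system in $x$ whose coefficients are continuous in $(t,x)$ and affine in $z$. If $(t,z)$ ranges over a compact set and $\varphi$ is a narrow bump function, then $\psi\mapsto\int\varphi\mathbf w\,dx$ is invertible on the solution space. In these coordinates, the second identity in \eqref{bilinear} gives a linear ODE in $t$ with coefficients analytic in $z$. We use this ODE to define the evolution. By the identity theorem, the evolution does not depend on the choices made, satisfies \eqref{bilinear} at all energies, and has the stated properties of $M$.

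Finally, $A_\pm=\mp(\psi_\pm\bar\psi_\pm'-\psi_\pm'\bar\psi_\pm)/(z-\bar z)$ is continuous, nonnegative at rational times, and strictly monotone in $x$. So neither $A_\pm$ nor $\psi_\pm$ ever vanishes. Now \eqref{mKdV} and \eqref{current} follow from \eqref{chain} and \eqref{bilinear}, with $\zeta=z$ and $\zeta=\bar z$, respectively.
\end{proof}

We normalize $\psi_\pm(0,0)=1$ and define
\[
X(t,x;z)=\log|\psi_-(t,x;z)|^2,\qquad Y(t,x;z)=\log\frac{A_-(t,x;z)}{A_-(0,0;z)}.
\]
The function $X$ is harmonic off the real axis, while $Y$ is better behaved near it. We have $\psi_+\psi_-=g(t,x)/g(0,0)$. So Lemma~\ref{L:local} gives
\begin{equation}\label{XY}
|X-Y|+\bigl(\log\|M\|^2-|X|\bigr)_+\lesssim\log\bigl(\kappa+K(0,0)+K(t,x)+|\Im z|^{-1}\bigr).
\end{equation}
By \eqref{current} and $Y'=U_-$, we have $\E|Y|\lesssim_{t,x}\kappa^C$. Since $\log\|M\|$ is subharmonic, it follows that $M$ almost surely has order at most $C$.

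It\^o's formula for $m_-^2$ gives $2\E(m_-^3+zm_-)=1$. Hence \eqref{mKdV} yields
\begin{equation}\label{mean}
\E X=\E Y=2\Re(t\Lambda-x\Omega),\qquad \Lambda(z):=1-(4z+V)\Omega(z).
\end{equation}
On $\R$ we have $\Re\Lambda=\gamma\cdot(4\lambda+V+1/\gamma)$. This has exactly one zero $\lambda_*$, at which its derivative is positive. Energies above $\lambda_*$ travel to the left and energies below it travel to the right.

\begin{lemma}\label{L:large}
Let $k=\sqrt{-z}$, with $\Re k>0$, and $\Theta=k(x+Vt)-4k^3t+\frac32t$. With suprema taken over $|x|\le R$ and $|z|\ge1$, $\Im z\ge\vartheta|z|$,
\[
\bigl\|\sup\kappa^{1/4}|m_\pm(0,0)\pm k|\bigr\|_p\lesssim1,\qquad
\bigl\|\sup\kappa^{1/4}|\log\psi_\pm(t,x)\pm\Theta|\bigr\|_p\lesssim1+R+|t|.
\]
\end{lemma}

\begin{proof}
By subharmonicity and summation over dyadic shells, it suffices to prove bounds with decay $\kappa^{-1/2}$ at each fixed $z$. Let $u=m_--k$. Then
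\[
u(x)=-\int_{-\infty}^x(B(y)-B(x))e^{k(y-x)}(k+m_-(y))\frac{\psi_-(y)}{\psi_-(x)}\,dy.
\]
Here $|\psi_-(y)/\psi_-(x)|^2\le U_-(y)/U_-(x)$, so Lemma~\ref{L:local} gives $\|u\|_p\lesssim\kappa^{-1/2}$. This controls the dependence on $x$.

Since $u'+2ku=q-u^2$, the function $u$ is within $O(\kappa^{-2})$ in $L^p$ of the Gaussian process $u_0(x)=\int_{-\infty}^xe^{-2k(x-y)}dB(y)$. This process has $\E u_0^2=1/(4k)$ and correlation length $O(1/\kappa)$. Thus $\|\int\varphi\,(ku^2-\frac14)\,dx\|_p\lesssim\kappa^{-1/2}$ for a fixed bump $\varphi$. Now test \eqref{mKdV} against $\varphi$ and use
\[
2m_-^3+6zm_-=-4k^3+6ku^2+2u^3.
\]
The other sign is symmetric.
\end{proof}

Let $\eta_0=T^{-C_0}$, where $C_0=\max\{20,4/c_0\}$. Below, $\eps>0$ is arbitrarily small.

\begin{lemma}\label{L:conc}
Let $|t|,|t'|,|x|,|x'|\le2T$. For $z\in\mathcal S_\vartheta$,
\[
\bigl\|(Y-\E Y)(t,x;z)-(Y-\E Y)(t',x';z)\bigr\|_p\lesssim\kappa^CT^\eps(1+|t-t'|+|x-x'|)^{1/2},
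\]
with $C$ independent of $p$ and $\eps$. For bounded $z,z'$ with $|z-z'|\le10\eta_0$,
\[
\|Y(t,x;z)-Y(t,x;z')\|_p\lesssim T^\eps.
\]
\end{lemma}

\begin{proof}
Let $F(x)$ be a polynomial in $\Xi_-(x)$ and $\Re z$, and let $\zeta$ be bounded and supported in an interval of length $R\lesssim T$. By Lemma~\ref{L:loc}, we may replace $F(x)$ by its conditional expectation given the noise within distance $T^\eps$ of $x$. Then $\int\zeta F$ splits into $O(T^\eps)$ sums of independent variables. Rosenthal's inequality gives
\[
\Bigl\|\int\zeta\,(F-\E F)\Bigr\|_p\lesssim\kappa^CT^\eps R^{1/2},\qquad
\Bigl\|\int\zeta\,(F(z)-F(z'))\Bigr\|_p\lesssim T^\eps.
\]
For the second bound we used $\E|F(z)-F(z')|^p\lesssim_pT^{-2}$, which follows from \eqref{Holder}.

As $Y'=U_-$, this controls spatial increments. It also controls the difference between $Y$ and its average against $R^{-1}\varphi(\cdot/R)$. By \eqref{current}, the time derivative of this average is $R^{-1}$ times a sum of integrals of the same type. Take $R=1+|t-t'|$ for the first claim and $R=T$ for the second. Real energies are included by Fatou's lemma.
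\end{proof}

Let $\DD=\overline{D(\lambda_*,1)}$ and $\Sigma_\pm=\{z:|\arg(\pm(z-\lambda_*))|\le\vartheta_0\}$. By \eqref{Omega}, we can fix $\vartheta_0$ so small that $i\notin\Sigma_\pm$, that
\[
\pm\Re\Lambda(z)\gtrsim\min\{1,|z-\lambda_*|\}\quad\text{on }\Sigma_\pm,
\]
and that $\pm\Re(-k^3)\gtrsim\kappa^3$ far out on $\partial\Sigma_\pm$. We fix a sufficiently small $b>0$ and set
\[
\eta=T^{-\frac12+2b},\qquad R_0=T^{20},\qquad \cC=D(\lambda_*,\eta/2)\cup\overline{\C\setminus(\Sigma_+\cup\Sigma_-)}.
\]
We will consider integer times $t$ and points $x$ with
\begin{equation}\label{range}
T^{1-b}\le|t|\le2T,\qquad |x|\le T^{1/2}.
\end{equation}
Let $\cX$ be the convolution of $X$, in $z$, with a radial bump of mass one supported in $D(0,\eta_0)$. Note that $\cX=X$ when $|\Im z|\ge\eta_0$.

\begin{prop}\label{P:geom}
The following hold w.o.p., simultaneously for all $(t,x)$ in \eqref{range}. First, $K(0,0)+K(t,x)\le T^\eps$. Moreover:
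\begin{itemize}
\item[(i)] For $z\in\DD$, we have $|\cX(z)-2t\Re\Lambda(z)|\le T^{\frac12+\eps}$, and $\cX$ varies by at most $T^\eps$ on $D(z,4\eta_0)$.
\item[(ii)] For $z\in\DD\cup\cC$ with $|z|\le R_0$, we have $\log\|M\|^2\le|\cX|+T^\eps$ and $|\nabla\cX|\le T^C$.
\item[(iii)] For $z\in\cC$ with $|z|\ge R_0$, we have $|\log\psi_\pm\pm\Theta|\le1$ and $|\nabla X|\lesssim|t|\kappa$.
\item[(iv)] $\pm\operatorname{sgn}(t)\cX\ge2$ on $\Sigma_\pm\cap(\DD\cup\cC)\setminus D(\lambda_*,\eta/2)$.
\end{itemize}
\end{prop}

\begin{proof}
The bound on $K$ is a Gaussian tail estimate, and (iii) follows from Lemma~\ref{L:large}. As $|Y'|\lesssim\kappa+K$, it suffices to estimate $Y$ at integer $x$.

Take an $\eta_0$-net of nonreal points $z_j$ in $\DD$. By Lemma~\ref{L:conc} and a union bound, w.o.p. each $Y(z_j)$ is within $T^{1/2+\eps}$ of its mean, and the average of $|Y-Y(z_j)|$ over $D(z_j,10\eta_0)$ is at most $T^\eps$. By \eqref{XY}, the average of $|X-Y(z_j)|$ is then $O(T^\eps)$. After renaming $\eps$, this proves (i). Since $\log\|M\|$ is subharmonic, it also proves the first part of (ii) on $\DD$. On $\cC\setminus\DD$, that part is \eqref{XY}. The gradient bound holds because the integral of $|X|$ over $D(0,2R_0)$ is $O(T^C)$ w.o.p.

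On $\DD$, claim (iv) follows from (i), since $\eta|t|\ge T^{1/2+b}$. On the rest of $\partial\Sigma_\pm$, use Lemma~\ref{L:conc} and the mean value property when $|z|\le T^{2b}$. Use Lemma~\ref{L:large} when $|z|\ge T^{2b}$.
\end{proof}

Fix a smooth function $\chi_0:\R\to[0,1]$ that vanishes on $(-\infty,-1]$ and equals one on $[1,\infty)$. Put $\chi=\chi_0(\cX)$ on $\DD\cup\cC$. By (iv), it extends smoothly to $\C$ by constants, and $\nabla\chi$ is supported in $\cC\cap\{|\cX|\le1\}$. By (iii), for $|z|\approx R\ge R_0$ this support lies within $O(1/(|t|\kappa))$ of the regular curves $\Re\Theta=0$. Consequently,
\begin{equation}\label{strip}
\int_{|z|\approx R}\frac{|\nabla\chi(z)|}{|z-\zeta|}\,d^2z\lesssim\frac{R\log R}{R+|\zeta|}\qquad\text{for all }\zeta\in\C.
\end{equation}

\section{Long-time stability}\label{S:stability}

An atom $(\pm,\lambda,y)$ is \emph{slow} if $|\lambda-\lambda_*|\le\eta$. Otherwise it is \emph{incoming} if $\pm(\lambda-\lambda_*)>0$ and \emph{outgoing} if $\pm(\lambda-\lambda_*)<0$. This splits $\omega$ into independent parts $\omega^{\rm slow}$, $\omega^{\rm in}$, and $\omega^{\rm out}$. Let $\cK$ be the set of slow atoms with $y\le T^{1/2+3b}$, so that $\nu(\cK)\lesssim T^{5b}$.

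Restricting the integrals in \eqref{mrep} to $\lambda>\lambda_*+\eta$ or to $\lambda<\lambda_*-\eta$ gives four functions $\mathsf c(z)$. Two of them depend on $\omega^{\rm in}$ and two on $\omega^{\rm out}$. We record them to finite precision.

\begin{lemma}\label{L:Z}
For $H\in\{T^b,T^{3b}\}$ there is a function $Z_H=(Z^{\rm in}(\omega^{\rm in}),Z^{\rm out}(\omega^{\rm out}))$, taking $e^{O(H^3)}$ values, such that the following implications hold w.o.p. for any two coupled white noises.
\begin{itemize}
\item[(a)] If $Z_H=\wt Z_H$, then $|\mathsf c-\wt{\mathsf c}|\lesssim e^{-3H}\kappa^{1/2}$ on $\cC$, for all four functions.
\item[(b)] If $\wt\omega=\omega+p$, where $p$ has $y\ge T^{3/4}$, then $Z_H=\wt Z_H$.
\item[(c)] If $H=T^b$ and $E_L$ occurs with $L=T^{2b}$, then $Z_H=\wt Z_H$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\cC$ by discs $D(z_j,c(\eta+|z_j-\lambda_*|))$, with $c$ small and $O(1)$ discs per dyadic scale. On the tripled discs, $\mathsf c$ has variance $O(\eta^{-1}\kappa^{-1})$. So w.o.p. $|\mathsf c|\le e^H$ on all the doubled discs.

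For each of the $O(H)$ discs that meet $D(0,e^{16H})$, rescale the doubled disc to the unit disc and take the first $\lceil10H\rceil$ Taylor coefficients of $\mathsf c$. Truncate their real and imaginary parts at $\pm e^H$ and round them to a grid of mesh $e^{-4H}$. This defines $Z_H$ and gives (a). By averaging, we can position the grid so that w.o.p. no coefficient lies within $e^{-6H}$ of a rounding threshold. This gives (b).

Let $\Gamma$ consist of the two rays from the endpoint of the half-line defining $\mathsf c$, at angle $\vartheta_0/4$ to that half-line. By Cauchy's formula, on the doubled discs,
\[
|\mathsf c-\wt{\mathsf c}|\lesssim\eta^{-1}\int_\Gamma|m_\pm-\wt m_\pm|\,\frac{|dz|}{\langle z\rangle}.
\]
By \eqref{mrep}, $m_\pm$ has variance $O(\kappa/|\Im z|)$. Interpolating with Lemma~\ref{L:loc}, we see that the integral has expectation $O(e^{-cL})$ on $E_L$. This proves (c).
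\end{proof}

We now compare two samples $q$ and $\wt q$ at a point $(t,x)$ in \eqref{range}. Write $\delta_\pm=\wt m_\pm(0,0)-m_\pm(0,0)$. In the next lemma, $q$ satisfies the conclusions of Proposition~\ref{P:geom}. Both samples are assumed to have the almost sure properties of Section~\ref{S:transfer}, but no quantitative bound on $\wt q$ is needed.

\begin{lemma}\label{L:dbar}
Let $H\ge T^b$ and $\bD(z)=I+\bN/(\lambda-z)$, where $\lambda\in\DD\cap\R$ and $\bN$ is nilpotent with $\|\bN\|\le T$. Let $f$ be a function for which
\[
P=\wt M\begin{pmatrix}1&0\\ f&1\end{pmatrix}M^{-1}\bD^{-1}
\]
extends to a $C^1$ function on $\C$. Assume that $|\bar\partial f|\,\|\bD M\|^2\le e^{-2H}$ for $|z|\le R_0$. For $|z|\ge R_0$, assume that
\begin{equation}\label{f}
f=\chi\delta_++(1-\chi)\delta_-,
\end{equation}
that $|\delta_\pm|\le e^{-2H}\kappa^{1/2}$ on $\cC$, and that $f$ is holomorphic with polynomial growth off $\cC$. Then
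\begin{equation}\label{close}
\wt\psi_\pm(t,x;z)=[\bD\Psi_\pm]_1(t,x;z)+O\bigl(T^Ce^{-2H}|\psi_\pm(t,x;z)|\bigr)
\end{equation}
at each $z\in\DD\cup\cC$ with $|z|\lesssim1$ and $\Im z\ge\eta_0$ at which \eqref{f} holds and $|\delta_\pm|\le e^{-2H}$.
\end{lemma}

\begin{proof}
Let $\mathbf p=(P_{11},P_{12})$ and $v=\bD Me_2$, and write $v^\perp=(v_2,-v_1)$. Direct multiplication gives $\mathbf pv=\wt M_{12}$ and
\begin{gather}
\mathbf p\,\bD\Psi_\pm=\wt\psi_\pm+(f-\delta_\pm)\wt M_{12},\label{p1}\\
\bar\partial\mathbf p=(\bar\partial f)(\mathbf pv)\,v^\perp.\label{p2}
\end{gather}

We first show that $(P_{11},\kappa P_{12})\to(1,0)$ at infinity. Let $z\to\infty$ in a closed sector away from $\R$. By Lemmas~\ref{L:local} and~\ref{L:large},
\[
\wt\psi_\pm/\psi_\pm\to1,\qquad \delta_\pm=o(\kappa),\qquad |\wt M_{12}|\lesssim\kappa^{-1}(|\psi_+|+|\psi_-|).
\]
Moreover, $|\psi_\mp|\lesssim|\psi_\pm|$ wherever $f\ne\delta_\pm$, by the choice of $\chi$. So \eqref{p1} shows that $\mathbf p\,\bD(1,m_\pm)^T\to1$ for both signs. Since $|m_\pm|\lesssim\kappa\lesssim|m_+-m_-|$, the claim follows in the sector. In thin sectors around the two real half-axes, $\mathbf p$ is holomorphic and of finite order. The Phragm\'en--Lindel\"of principle gives the claim there.

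In particular, $\mathcal N=\sup(|P_{11}|+\kappa|P_{12}|)$ is finite. By Proposition~\ref{P:geom}(iii), $\kappa|v_1|+|v_2|\lesssim1$ on the support of $\nabla\chi$ when $|z|\ge R_0$. Hence \eqref{p2} gives
\[
|\bar\partial P_{11}|+\kappa|\bar\partial P_{12}|\lesssim\mathcal Ne^{-2H}\bigl(T^C1_{|z|\le R_0}+\kappa^{-1/2}|\nabla\chi|1_{|z|\ge R_0}\bigr).
\]
By the Cauchy--Pompeiu formula and \eqref{strip},
\[
|P_{11}-1|+\kappa|P_{12}|\lesssim\mathcal NT^Ce^{-2H}\quad\text{on }\C.
\]
Thus $\mathcal N\le2$. Finally, we return to \eqref{p1}. At the points in question, wherever $f\neq\delta_\pm$ we have $|\wt M_{12}|\lesssim T^C\|M\|\lesssim T^{C}|\psi_\pm|$. This proves \eqref{close}.
\end{proof}

As $g(t,x)=g(0,0)\psi_+\psi_-$, the estimate \eqref{close} also compares the Green's functions.

\begin{prop}[Outgoing atoms]\label{P:out}
Let $\omega,\wt\omega$ be white noises that have the same incoming atoms, the same atoms in $\cK$, and the same value of $Z_H$. Then w.o.p.
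\[
|\wt g(t,x;i)-g(t,x;i)|\le e^{-H}
\]
for all $(t,x)$ in \eqref{range} with $t>0$. The same holds for $t<0$ if `incoming' is replaced by `outgoing'.
\end{prop}

\begin{proof}
Let $t>0$. Write $\delta_\pm=\delta_\pm^1+\delta_\pm^2$, where the terms come from the outgoing and the slow atoms, respectively. Let $\varphi$ be a bump that equals one on $D(\lambda_*,2\eta)$ and is supported in $D(\lambda_*,3\eta)$. Take $\bN=0$ and
\[
f=\chi\delta_+^1+(1-\chi)\delta_-^1+(1-\varphi)\bigl(\chi\delta_+^2+(1-\chi)\delta_-^2\bigr).
\]
The singularities of $\delta_+^1$ lie in $(-\infty,\lambda_*-\eta]$, near which $\chi=0$. Those of $\delta_-^1$ lie in $[\lambda_*+\eta,\infty)$, near which $\chi=1$. So $f$ is smooth.

Lemma~\ref{L:Z}(a) bounds $\delta_\pm^1$ on $\cC$. The slow atoms outside $\cK$ have total mass at most $\exp(-\frac12T^{1/2+3b})$ w.o.p. By Proposition~\ref{P:geom}, $\|M\|^2\lesssim e^{T^\eps}$ on the support of $\nabla\chi$ in $D(0,R_0)$, and $\|M\|^2\le\exp(CT^{1/2+2b})$ on the support of $\varphi$. Thus Lemma~\ref{L:dbar} applies. For $t<0$, the values of $\chi$ on the two half-axes are exchanged.
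\end{proof}

We next determine the effect of one atom. For $\lambda\in\R$ and $0\le\theta\le1$, let
\begin{equation}\label{G}
\cG_\theta(\lambda,z)=g(z)\prod_\pm\Bigl(1+\theta\,U_-(\lambda)\frac{m_-(\lambda)-m_\pm(z)}{\lambda-z}\Bigr),
\end{equation}
with all quantities evaluated at $(t,x)$. This is the classical double commutation formula for the insertion of an eigenvalue at $\lambda$.

\begin{prop}[One atom]\label{P:atom}
Let $\wt\omega=\omega+p$, where $p=(+,\lambda,y)$, $|\lambda-\lambda_*|\le\frac12$, and $y\ge T^{4b}$. Let $z\in\DD\cup\cC$, with $|z|\lesssim1$ and $\Im z\ge\eta_0$.
\begin{itemize}
\item[(a)] Suppose $|z-\lambda|\ge2\eta_0$. Then w.o.p., at all $(t,x)$ in \eqref{range} with $\cX(\lambda)\le y-T^{4b}$,
\[
|\wt g(z)-g(z)|+|\wt X(z)-X(z)|\le e^{-T^{3b}}.
\]
\item[(b)] Fix $(t,x)$ in \eqref{range}. Then w.o.p., if $\cX(\lambda)\ge T^{4b}$, we have $|\wt g(z)-\cG_\theta(\lambda,z)|\le e^{-T^{3b}}$, where
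\begin{equation}\label{theta}
\log\frac\theta{1-\theta}=Y(t,x;\lambda)-y+\log\frac{g(0,0;\lambda)^2}{U_-(0,0;\lambda)}=\cX(\lambda)-y+O(T^\eps).
\end{equation}
\end{itemize}
The same holds for $p=(-,\lambda,y)$, after replacing $\cX$ by $-\cX$ and replacing $m_\pm,U_-,A_-$ by $-m_\mp,U_+,A_+$ in \eqref{G} and \eqref{theta}.
\end{prop}

\begin{proof}
Let $w=e^{-y}$, so that $\delta_+=w/(\lambda-z)$ and $\delta_-=0$. We use Lemma~\ref{L:dbar} with $H=T^{3b}$.

For (a), take $\bN=0$ and $f=(1-\varphi)\chi\delta_+$. Here $\varphi=1$ on $D(\lambda,\eta_0)$ and $\varphi$ is supported in $D(\lambda,2\eta_0)$. By Proposition~\ref{P:geom}, $w\|M\|^2\le\exp(CT^\eps-T^{4b})$ on the support of $\bar\partial f$ in $D(0,R_0)$. This proves (a).

For (b), take $f=\chi\delta_+$; now $\chi=1$ on $D(\lambda,\eta_0)$. Let $v=Me_2$. Near $\lambda$ we have $P=\wt MM^{-1}(I+fvv^\perp)\bD^{-1}$. Expansion at $\lambda$ shows that the pole cancels if
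\[
\bN=\frac{w\,vv^\perp}{1-w\det(v,\dot v)}\Big|_{z=\lambda}.
\]
To evaluate this, write
\[
v=g(0,0)\,\psi_-\bigl[(1,m_-)^T-r\,(1,m_+)^T\bigr],\qquad r=\frac{\psi_+}{\psi_-}=\frac{g(t,x)}{g(0,0)\psi_-^2}.
\]
By Lemmas~\ref{L:local} and~\ref{L:real}, w.o.p. the quantities $m_\pm$, $U_\pm$, $1/U_\pm$, $g$, and $1/g$ at energy $\lambda$ are bounded by $e^{T^\eps}$, both at $(0,0)$ and at $(t,x)$. Lemma~\ref{L:conc} then gives $X(\lambda)=\cX(\lambda)+O(T^\eps)$, and hence the second equality in \eqref{theta}. By Proposition~\ref{P:geom} and Cauchy's estimate,
\[
\|M(\lambda)\|+\|\dot M(\lambda)\|\le e^{CT^\eps}|\psi_-(\lambda)|.
\]
It follows that $|r|+|\dot r|\le\exp(CT^\eps-T^{4b})$ at $\lambda$. Since $\dot m_-=-1/U_-$, we obtain
\[
\bN=\theta\,U_-(1,m_-)^T(m_-,-1)\big|_{z=\lambda}+O(e^{-T^{4b}/2}).
\]
In particular, $\|\bN\|\le T$ by Lemma~\ref{L:local}. Now \eqref{close} gives (b). The proof for the other sign exchanges $\psi_+$ with $\psi_-$ and $\chi$ with $1-\chi$.
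\end{proof}

\begin{lemma}\label{L:gB}
For any two coupled white noises, the following holds w.o.p. If $|g(x;i)-\wt g(x;i)|\le e^{-T^{3b}}$ for $|x|\le T^{1/2}$, then $E_L$ occurs with $L=T^{2b}$, and it still occurs after any translation by at most $\frac12T^{1/2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:local} and \eqref{Ric}, w.o.p. both Green's functions are $O(T)$ in $C^{1,1/3}$ on this interval, and their reciprocals are $O(T)$. Interpolation gives $|g'-\wt g'|\lesssim Te^{-T^{3b}/4}$. Now integrate \eqref{Ric}.
\end{proof}

\section{Independence of the past and the future}\label{S:indep}

Fix $x_1,\dots,x_d$ and consider the observable $\cO(t)=(g(t,x_j;i))_{j\le d}$. Our estimates are uniform under a common translation of the $x_j$ by at most $T^{1/3}$. A \emph{name} is a sequence in $\C^d$ indexed by a given set of $O(T)$ integer times. We use the bounded metric
\[
\operatorname{dist}(\beta,\beta')=\frac1T\sum_t\min\{1,|\beta_t-\beta'_t|\}.
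\]
Let $\beta(\omega)$ be the name $(\cO(t))$ on an interval of integers in $[T^{1-b},2T]$. Fix $H\in\{T^b,T^{3b}\}$ and put
\[
Z=Z_H,\qquad \cP=\sigma(\omega^{\rm out},\omega^{\rm slow},Z).
\]
A \emph{test function} is a function $F(\omega;\beta)$, bounded by one, that is $\cP$-measurable in $\omega$ and $1$-Lipschitz in $\beta$.

Adding a slow atom may change the name at a positive proportion of the times. We show that it nevertheless has little effect on the conditional law of the name.

\begin{lemma}\label{L:slow}
There is a function $\mathcal E$ with $\int_\cK\mathcal E\,d\nu\lesssim T^{-b/2}$ such that for $p\in\cK$ and every test function,
\[
\bigl|\E F(\omega;\beta(\omega+p))-\E F(\omega;\beta(\omega))\bigr|\le\mathcal E(p).
\]
\end{lemma}

\begin{proof}
The slow atoms with $y<T^{4b}$ have measure $O(\eta T^{4b})$, so the trivial bound suffices for them. We treat $p=(+,\lambda,y)$ with $y\ge T^{4b}$; the other sign is symmetric. Let $\cO^+(t)$ be the vector of the values of $\cG_1(\lambda_*,i)$ at the points $(t,x_j)$. By \eqref{Holder}, replacing $\lambda_*$ here by $\lambda'$ causes a mean error $O(|\lambda'-\lambda_*|^{c_0/2})$.

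\emph{Step 1: The effect of $p$.} Cut the time interval into $n\lesssim T^{6b}$ blocks $[t_j,t_{j+1})$, $0\le j<n$, of length at most $T^{1-6b}$. Define
\[
X_j=X(t_j,x_1;\lambda+i\eta_0),\qquad \sigma_j=1_{\{X_j>y\}}.
\]
Let $\beta^k(\omega)$ be the name that equals $\cO^+$ on the blocks with $j<k$ and $\sigma_j=1$, and equals $\cO$ elsewhere. Thus $\beta^0=\beta$.

Put $R=T^{(1-5b)/2}$. By Lemma~\ref{L:conc}, \eqref{XY}, \eqref{mean}, and Proposition~\ref{P:geom}(i), w.o.p. $\cX(\lambda)=X_j+o(R)$ at all observation points in block $j$. So Proposition~\ref{P:atom} applies throughout that block unless $|X_j-y|\le R$. Integrating first in $y$, we find
\begin{equation}\label{anti}
\int_\cK\PP(|X_j-y|\le r)\,d\nu\lesssim\eta r\qquad\text{for all }r>0.
\end{equation}
Consequently,
\[
\int\E\operatorname{dist}\bigl(\beta(\omega+p),\beta^n(\omega)\bigr)\,d\nu(p)\lesssim\eta R+T^{5b}\eta^{c_0/2}\lesssim T^{-b/2}.
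\]

\emph{Step 2: Imitation by faster atoms.} We compare $\beta^k$ and $\beta^{k+1}$, which agree unless $\sigma_k=1$. Let $\beta^\sharp$ equal $\beta^k$ before $t_k$ and equal $\cO^+$ from $t_k$ on. We will show that
\begin{equation}\label{switch}
\E\bigl[\sigma_kF(\omega;\beta^l)\bigr]\approx\E\bigl[\sigma_kF(\omega;\beta^\sharp)\bigr]\qquad\text{for both }l=k\text{ and }l=k+1.
\end{equation}

Let $\mathcal B$ be the set of atoms $(+,\lambda',y')$ with
\[
\lambda'-\lambda_*\in[T^{-1/8},2T^{-1/8}],\qquad \frac{y'}{2\Re\Lambda(\lambda')}-t_l\in[T^{3/4},2T^{3/4}].
\]
These atoms are incoming, and $\nu(\mathcal B)\approx T^{1/2}$. Choose $p'$ independently of $\omega$ with law $\nu|_{\mathcal B}/\nu(\mathcal B)$. The law of $\omega+p'$ has density $\#(\omega\cap\mathcal B)/\nu(\mathcal B)$. So there is a white noise $\wt\omega$ that equals $\omega+p'$ except with probability $O(T^{-1/4})$. We evaluate the left side of \eqref{switch} at $\wt\omega$, and we discard this exceptional event. By Lemma~\ref{L:Z}(b), $F(\wt\omega;\cdot)=F(\omega;\cdot)$ w.o.p.

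For $t\le t_l$, Proposition~\ref{P:geom}(i) gives $\cX(\lambda')\le y'-T^{4b}$, uniformly in $x$. So Proposition~\ref{P:atom}(a) applies. It shows that $\cO(t)$ changes negligibly, and by Lemmas~\ref{L:gB} and~\ref{L:loc} so does $\cO^+(t)$. It also shows that $\sigma_0,\dots,\sigma_k$ do not change, unless $|X_j-y|\le1$ for some $j$.

For $t\ge t_l+3T^{3/4}$, we have $\cX(\lambda')\ge y'+T^{4b}$. By Proposition~\ref{P:atom}(b), $\wt\cO(t)$ equals $\cO^+(t)$ up to a mean error $O(T^{-c_0/16})$. The intermediate times contribute $O(T^{-1/4})$ to the distance between names.

Thus \eqref{switch} holds with error $O(T^{-c_1}+\sum_j\PP(|X_j-y|\le1))$, where $c_1>0$ does not depend on $b$. We sum over $k$ and integrate in $p$, using \eqref{anti}. The total error is $O(T^{11b-c_1}+n^2\eta)$, which is acceptable for small $b$.
\end{proof}

\begin{prop}\label{P:key}
Let $F$ be a test function and let $\overline F(Z;\cdot)=\E[F(\omega;\cdot)\,|\,Z]$. Then
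\[
\E F(\omega;\beta(\omega))=\E\overline F(Z;\beta(\omega))+O(T^{-b/2}).
\]
\end{prop}

\begin{proof}
For $0\le s\le1$, form $\omega_s$ by deleting each atom of $\omega$ in $\cK$ with probability $s$ and adding an independent Poisson process of intensity $s\nu|_\cK$. Differentiating the Poisson intensities, we obtain
\[
\tfrac d{ds}\E F(\omega;\beta(\omega_s))=\int_\cK\E\bigl[\Delta_p(\omega)-\Delta_p(\omega+p)\bigr]\,d\nu(p),
\]
where $\Delta_p(\xi)=F(\xi;\beta(\omega_s+p))-F(\xi;\beta(\omega_s))$. The conditional expectations of $F(\omega;\cdot)$ and $F(\omega+p;\cdot)$ given $\omega_s$ are test functions for the white noise $\omega_s$. So the derivative is $O(T^{-b/2})$ by Lemma~\ref{L:slow}.

Now form $\omega^*$ from $\omega_1$ by resampling the slow atoms outside $\cK$, and by resampling the outgoing atoms conditionally on $Z^{\rm out}$. By Proposition~\ref{P:out}, $\beta(\omega^*)$ and $\beta(\omega_1)$ differ negligibly. The law of $\omega^*$ given $\cP$ is the law of $\omega$ given $Z$. Therefore $\E F(\omega;\beta(\omega^*))=\E\overline F(Z;\beta(\omega))$.
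\end{proof}

Let $\omega'$ be obtained from $\omega$ by resampling the incoming atoms conditionally on $Z^{\rm in}$. Call a random element $W$ of a metric space a \emph{past variable} if $W(\omega)$ and $W(\omega')$ are at mean distance $O(T^{-1})$. Let $F(W;\beta)$ be bounded and Lipschitz in both arguments. Applying Proposition~\ref{P:key} to $\E[F(W(\omega');\cdot)\,|\,\omega]$, we obtain
\begin{equation}\label{Markov}
\E F(W;\beta)=\E\overline F(Z;\beta)+O(T^{-b/2}),\qquad \overline F(Z;\cdot)=\E[F(W;\cdot)\,|\,Z].
\end{equation}
By Theorem~\ref{T:KMV}, any space-time point may serve as the origin here. We will use two origins whose variables $Z$ are almost independent.

\begin{prop}\label{P:indep}
For integers $T$, the name $(\cO(t))_{-T\le t<T}$ can be coupled with the concatenation of independent copies of its two halves so that the mean distance is $O(T^{-b/2})$.
\end{prop}

\begin{proof}
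Let $s=\lceil T^{1-b}\rceil$, and let $\alpha$ and $\beta$ be the names on $[-T,-2s]$ and $[s,T)$. The omitted times contribute $O(T^{-b})$. By Kantorovich duality, it suffices to show that
\begin{equation}\label{goal}
\E F(\alpha;\beta)=\E F(\alpha';\beta)+O(T^{-b/2})
\end{equation}
for bounded Lipschitz $F$, where $\alpha'$ is an independent copy of $\alpha$.

Let $Z_1$ be the variable $Z_{T^{3b}}$ based at $(0,0)$. With $L=T^{2b}$, let $Z^{(j)}$ be the variable $Z_{T^b}$ based at $(-s,3jL)$, for $1\le j\le T^{1/4}$. For each $j$, resample $q(-s)$ outside $[3jL-L,3jL+L]$. By Lemma~\ref{L:Z}(c), this produces independent variables that agree with the $Z^{(j)}$ w.o.p. The sum of their mutual informations with $Z_1$ is at most the entropy of $Z_1$, which is $O(T^{9b})$. By Pinsker's inequality, we can fix $j$ so that, for $Z_0:=Z^{(j)}$, the law of $(Z_0,Z_1)$ is within $O(T^{-1/10})$ of the product of its marginals in total variation.

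For the origin $(-s,3jL)$ and $H=T^b$, the name $\alpha$ is a past variable by Proposition~\ref{P:out}. So \eqref{Markov} gives
\[
\E F(\alpha;\beta)=\E F_0(Z_0;\beta)+O(T^{-b/2}),\qquad F_0(Z_0;\cdot)=\E[F(\alpha;\cdot)\,|\,Z_0].
\]
For the origin $(0,0)$ and $H=T^{3b}$, $Z_0$ is a past variable in the discrete metric. This follows from Proposition~\ref{P:out}, Lemma~\ref{L:gB}, and Lemma~\ref{L:Z}(c). So we may next replace $F_0(Z_0;\cdot)$ by $\E[F_0(Z_0;\cdot)\,|\,Z_1]$. By our choice of $j$, the expected uniform distance between this function and $\E F(\alpha;\cdot)$ is $O(T^{-1/10})$. This proves \eqref{goal}.
\end{proof}

\section{The Bernoulli property for KdV on the line}\label{S:Bernoulli}

We use three classical facts.
\begin{itemize}
\item[(B1)] A stationary finite-valued process is Bernoulli if its $\bar d$-distance to the independent concatenation of its $n$-blocks tends to zero as $n\to\infty$ \cite{Sh}. Here $\bar d$ is the limit, over long words, of the minimal expected Hamming distance per symbol.
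\item[(B2)] A transformation generated by an increasing sequence of Bernoulli factors is Bernoulli \cite{Orn}.
\item[(B3)] Bernoulli flows of equal entropy, finite or infinite, are isomorphic \cite{Orn}.
\end{itemize}

\begin{theorem}\label{T:main}
Let $V\in\R$. The flow that takes $q^0$ to the KdV solution of \cite{KMV} at time $t$, translated by $Vt$, is a Bernoulli flow of infinite entropy with respect to white noise measure. In particular, it is isomorphic to the translation flow and to the Airy flow on white noise.
\end{theorem}

\begin{proof}
\emph{The Bernoulli property.} Consider the finite partition generated by finitely many events $\{W>a\}$, where each $W$ is the real or imaginary part of some $g(x_j;i)$. We use only thresholds for which $\PP(|W-a|<r)\lesssim r$; almost every $a$ qualifies.

By Proposition~\ref{P:indep}, the $2n$-blocks of the resulting process are within expected Hamming distance $O(n^{-b/4})$ per symbol of two independent $n$-blocks. By induction, its $2^kn$-blocks are within
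\[
\sum_{j<k}O\bigl((2^jn)^{-b/4}\bigr)=O(n^{-b/4})
\]
of $2^k$ independent $n$-blocks. The limit defining $\bar d$ exists by superadditivity. So the process is Bernoulli by (B1).

By \eqref{Ric}, the values $g(x;i)$ at rational $x$ determine $q$. Hence an increasing sequence of these partitions generates the whole $\sigma$-algebra. By (B2), the time-one map is Bernoulli.

\emph{Insertion of an eigenvalue.} Let $J=[\lambda_*+\frac14,\lambda_*+\frac12]$ and $\Gamma=(g(t,0;\cdot))_{t\in\Z}$. We record analytic functions by their values on a sequence in $\cC$ that converges to $i$. For $\lambda\in J$ and $\theta\in[\frac14,\frac34]$, let $\Gamma^{\lambda,\theta}$ be the sequence of functions $\cG_{\theta_t}(\lambda,\cdot)$ at the points $(t,0)$, where
\[
\frac{\theta_t}{1-\theta_t}=\frac\theta{1-\theta}\,e^{Y(t,0;\lambda)}.
\]
By \eqref{G} and Lemma~\ref{L:real}, $\cG_\theta(\lambda,\cdot)$ has a point mass at $\lambda$:
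\begin{equation}\label{mass}
\lim_{r\downarrow0}r\Im\cG_\theta(\lambda,\lambda+ir)=\theta(1-\theta)U_-(\lambda).
\end{equation}
We claim that for $a>0$ and Borel $F\ge0$,
\begin{equation}\label{ac}
\int_J\int_{1/4}^{3/4}\E\bigl[F(\Gamma^{\lambda,\theta})1_{\{\theta(1-\theta)U_-(0,0;\lambda)>a\}}\bigr]\,d\theta\,d\lambda\lesssim_a\E\bigl[F(\Gamma)\Im g(0,0;i)\bigr].
\end{equation}

It suffices to treat bounded Lipschitz $F$ depending on finitely many coordinates. Let $n_T$ count the atoms $(+,\lambda,y)$ of $\omega$ with
\[
\lambda\in J,\qquad y\le T^2,\qquad \eta_0\Im g(T,0;\lambda+i\eta_0)>a.
\]
Except with probability $O(T^4\eta_0)$, their energies are $\eta_0$-separated. In that case, the Herglotz representation gives $n_T\lesssim_a\Im g(T,0;i)$. Let $F_T$ denote $F(\Gamma)$ shifted in time by $T$. Then $\E[F_Tn_T]$ is bounded by the right side of \eqref{ac}, up to $o(1)$.

On the other hand, evaluate $\E[F_Tn_T]$ by Mecke's formula and Proposition~\ref{P:atom}(b). The latter applies because $\cX(\lambda)\approx T$ w.o.p. Change variables from $y$ to $\theta$ using \eqref{theta} at $(T,0)$, and keep only $\theta\in[\frac14,\frac34]$. Letting $T\to\infty$ and using stationarity, \eqref{mass}, and Fatou's lemma, we obtain \eqref{ac}.

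\emph{Infinite entropy.} Let $Q_t(\Gamma)$ be the finite set of points of $J$ at which the Herglotz measure of $g(t,0;\cdot)$ has mass greater than $a$. Choose $a$ so small that the event in \eqref{ac} has positive measure. We also require that some point of $J$ has mass in $[a-r,a+r]$ with probability only $O(r)$; almost every $a$ qualifies.

We claim that for each $(\lambda,\theta)$, almost surely
\begin{equation}\label{samepast}
Q_t(\Gamma^{\lambda,\theta})=Q_t(\Gamma)\quad\text{for all sufficiently negative }t.
\end{equation}
Let $\mathbf G$ be the symmetric part of $g\,(1,m_+)^T(1,m_-)$. This is the Weyl matrix, a matrix-valued Herglotz function. We have $\cG_\theta=(\bD\mathbf G\bD^T)_{11}$, where $\bD$ is built from $\bN=\theta U_-(1,m_-)^T(m_-,-1)$ at energy $\lambda$. So at time $t$, the masses at points of $J\setminus\{\lambda\}$ change by at most
\[
C\theta_t\bigl(1+|\Xi_-(\lambda)|^2\bigr)\tr\dot{\mathbf G}(\lambda).
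\]
The factor multiplying $\theta_t$ is stationary, and it has a fractional moment by Lemma~\ref{L:real}. By \eqref{mean} and Lemma~\ref{L:conc}, $\theta_t$ almost surely decays exponentially as $t\to-\infty$. The new mass \eqref{mass} tends to zero as well. Thus \eqref{samepast} follows from the Borel--Cantelli lemma.

Suppose that the time-one map had finite entropy $h$. Then $Q_0$ would have conditional entropy at most $nh$ given $(Q_t)_{t\le-n}$, so its conditional law would be atomic. Hence for every $n$ there would be a countable set $S_n$, depending measurably on $(Q_t)_{t\le-n}$, such that $Q_0\subset S_n$ almost surely.

By \eqref{ac}, these inclusions also hold for $\Gamma^{\lambda,\theta}$, almost everywhere on the event appearing there. On that event, $\lambda\in Q_0(\Gamma^{\lambda,\theta})$. By \eqref{samepast}, it follows that $\lambda\in\bigcup_nS_n(\Gamma)$. This countable set does not depend on $(\lambda,\theta)$, so the event has measure zero by Fubini's theorem. This contradicts our choice of $a$. Hence the entropy is infinite.

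Finally, unit translation of white noise is the shift on its independent restrictions to unit intervals, so it is Bernoulli with infinite entropy. The Airy flow is conjugate to translation by the unitary change of Fourier variable $\xi\mapsto\xi^3$. The last assertion of the theorem now follows from (B3).
\end{proof}

\end{document}
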